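\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CR}{\mathcal R}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\ssminus}{\smallsetminus}
\newcommand{\chz}{c_{\mathrm{HZ}}}

\begin{document}

\title[Rational manifolds of infinite capacity]{Rational Symplectic
Manifolds of Infinite Hofer--Zehnder Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}


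\begin{abstract}
We show that a closed symplectic manifold with integral symplectic
class can have infinite Hofer--Zehnder capacity. Examples exist in
every dimension $2n\geq 42$, both among nilmanifolds and among complex
projective manifolds with a K\"ahler form.

The examples rest on a local result. For every $n\geq 11$ there is a
compact ten-dimensional polyhedron in $\R^n$ such that $U\times\T^n$
has capacity at least one for every neighborhood $U$ of the
polyhedron. The Hamiltonians giving this bound depend only on the
action variables.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}
The subject of this paper is the finiteness of the Hofer--Zehnder
capacity for closed symplectic manifolds. We prove that rationality of
the symplectic class does not force the capacity to be finite, even
when the manifold is complex projective. To do so, we construct
Hamiltonians of large oscillation, without fast periodic orbits, in
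arbitrarily small neighborhoods of a fixed set of high codimension.

\subsection{Closed manifolds of infinite capacity}
The Hofer--Zehnder capacity $\chz(W)$ measures how much an autonomous
Hamiltonian on $W$ can oscillate before its flow acquires a
non-constant periodic orbit of period at most one. When it is finite,
almost every compact regular level of a Hamiltonian carries a periodic
orbit, and the Weinstein conjecture holds for hypersurfaces in $W$;
see \cite{HZ,St}. For closed manifolds, upper bounds usually come from
holomorphic curves, \cite{HV,Lu}. Some hypothesis is needed, as the
following example shows.

\begin{Example}[Zehnder's tori, \cite{Ze}]
\label{ex:Zehnder}
Equip $\T^{2n}$, $n\geq 2$, with a linear symplectic form for which
the characteristic direction of the subtorus $\{x_1=0\}$ is
irrational. Then a function of $x_1$ has no non-constant periodic
orbits, and the capacity is infinite. Usher, \cite{Us}, transplanted
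this mechanism to many other closed manifolds by perturbing the
symplectic form near a suitable hypersurface.
\end{Example}

These examples depend on the periods of the symplectic form being
incommensurable. Call $(W,\omega)$ \emph{rational} if a positive
multiple of $[\omega]$ is an integral class. On a rational linear torus
the characteristics of every subtorus of codimension one are closed,
and the construction gives nothing. This leads to

\begin{Question}[Rational manifolds]
\label{q:rational}
Does every closed rational symplectic manifold have finite
Hofer--Zehnder capacity? Is this true at least for projective
manifolds with an integral K\"ahler form?
\end{Question}

As far as we know, all closed examples of infinite capacity in the
literature are irrational; see \cite{Be} for a recent use of them. The
parallel finiteness problem for disk cotangent bundles is discussed by
Bimmermann in \cite{Al}. We answer both parts of Question
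\ref{q:rational} in the negative (Theorem \ref{thm:closed}). In fact,
our manifolds contain a closed hypersurface all of whose neighborhoods
have infinite capacity (Theorem \ref{thm:torus}).

\subsection{Capacity of thin sets}
Let $U\subset\R^n$ be open, and regard $U\times\T^n$ as a domain in
action-angle variables. For convex $U$, the capacity is controlled by
the volume.

\begin{Example}[Convex sets]
\label{ex:convex}
By Minkowski's theorem, a bounded convex set $U$ lies in a slab
$\{c<\langle v,\cdot\rangle<c+w\}$, where $v\in\Z^n$ is primitive and
$w\leq C_n\operatorname{vol}(U)^{1/n}$. Hence $U\times\T^n$ embeds
into the symplectic cylinder of area $w$, and
$\chz(U\times\T^n)\leq w$. See \cite{ABT} for related systolic
inequalities.
\end{Example}

No such bound holds for general symplectic domains. Abbondandolo,
Bramham, Hryniewicz and Salom\~ao, \cite{ABHS}, and Sa\u{g}lam,
\cite{Sa}, constructed star-shaped domains of arbitrarily small volume
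without short closed characteristics on the boundary. These are the
closest precursors of our local result. Small volume alone, however,
does not tell us how to embed a domain into a given closed manifold.
For that purpose we need a positive answer to

\begin{Question}[Thin sets]
\label{q:thin}
Is there a compact polyhedron $K\subset\R^n$ of high codimension such
that $\chz(U\times\T^n)$ stays bounded away from zero as $U$ shrinks
to $K$?
\end{Question}

We show that a polyhedron of dimension ten suffices for all $n\geq 11$
(Theorem \ref{thm:thin}). The proof uses no holomorphic curves. Its
main tool is the $s$-cobordism theorem.

\subsection{Organization of the paper}
In Section \ref{sec:results} we state the results and outline the
construction. Its topological part occupies Section \ref{sec:valves},
where we build a three-dimensional complex, and Section
\ref{sec:plateaus}, where we thicken it. Theorem \ref{thm:thin} is
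proved in Section \ref{sec:Ham}, and Theorems \ref{thm:torus} and
\ref{thm:closed} in Section \ref{sec:closed}.

\section{Lower bounds for the capacity}
\label{sec:results}

\subsection{Admissible Hamiltonians}
A smooth, compactly supported function $H\geq 0$ on a symplectic
manifold $W$ is \emph{admissible} if it vanishes on a non-empty open
set, equals $\max H$ on a non-empty open set, and its flow has no
non-constant periodic orbit of period at most one. By definition,
$\chz(W)$ is the supremum of $\max H$ over admissible $H$. Orbits in
all free homotopy classes are taken into account. The capacity is
monotone under open symplectic embeddings and scales with the
symplectic form. Moreover, $\chz(W\times W')\geq\chz(W)$ when $W'$ is
closed.

Set $\T=\R/\Z$ and equip $\R^n\times\T^n$ with the form
$\sum dp_i\wedge d\theta_i$. The flow of a function $H(p)$ is linear on
each torus $\{p\}\times\T^n$, with velocity $\nabla H(p)$. Its orbits
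on this torus are non-constant and periodic of period at most one
exactly when $\nabla H(p)$ lies in
\begin{equation}
\label{eq:rays}
\CR=\bigcup_{v\in\Z^n\text{ primitive}}[1,\infty)\cdot v.
\end{equation}
These rays are disjoint and form a locally finite family, so $\CR$ is
closed. Every non-zero coordinate of a point of $\CR$ has absolute
value at least one.

\subsection{Thin sets}
Let $m\geq 4$ and $n=7+m$. Denote by $\Pi\subset\R^m$ the set of
vectors with at most three non-zero coordinates, and set
$$
K_L=(\R^7\times\Pi)\cap[-L,\,L]^n .
$$
This is a finite union of ten-dimensional cubes.

\begin{Theorem}
\label{thm:thin}
For every $a>0$ there exists $L>0$ such that
$$
\chz(U\times\T^n)\geq a
$$
for every open set $U\supset K_L$. The bound is realized by an
admissible Hamiltonian depending only on the action variables.
\end{Theorem}

\emph{Outline of the proof.} Write $p=(x,y)\in\R^7\times\R^m$. We
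first construct a function $H$ whose sublevel set $\{H\leq t\}$ is a
family of slightly rounded boxes in $\R^m$, parametrized by $x$. Each
box is very thin in all but three directions. As $t$ grows, a face of
the box either stays almost at rest at $y_i=0$ or moves outward with
speed at least one. After stretching the $x$-variables, $\nabla H$ can
lie in $\CR$ only at a corner of the box formed by resting faces, and
only if $H$ is critical in $x$ there.

For a given collection of faces, call the set of $x$ where all of them
rest a \emph{plateau}. Its boundary has two parts, since a moving face
can lie on either side of its resting position. If the plateau is a
product cobordism between these parts, an arbitrarily small
perturbation of $H$ removes the critical points. Thus the problem is
topological: all plateaus must be products, while at most three
directions are in use at each $x$.

\subsection{Mapping tori and closed manifolds}
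Write $\T^{40}=\T^{12}\times\T^{14}\times\T^{14}$ with coordinates
$(w,y,\theta)$. Let $\omega_0$ be the sum of the standard form on
$\T^{12}$ and $\sum dy_i\wedge d\theta_i$. Split $y=(y',y'')$ and
$\theta=(\theta',\theta'')$ into groups of seven coordinates. The map
$$
\psi(w,y',y'',\theta',\theta'')
=(w,\,y'+y'',\,y'',\,\theta',\,\theta''-\theta')
$$
preserves $\omega_0$, and its matrix satisfies $(\psi-1)^2=0$. For an
integer $k\neq 0$ and $r>0$, let $W_{k,r}$ be the quotient of
$\R\times(-r,r)\times\T^{40}$ by
$$
(t,h,u)\mapsto(t+1,\,h,\,\psi^k u),
$$
with the symplectic form $dh\wedge dt+\omega_0$. This is a
neighborhood of the mapping torus of $\psi^k$.

\begin{Theorem}
\label{thm:torus}
For every $k\neq 0$ and every $r>0$, we have $\chz(W_{k,r})=\infty$.
\end{Theorem}

The main result of the paper is the following consequence.

\begin{Theorem}
\label{thm:closed}
In every dimension $2n\geq 42$ there exist
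\begin{enumerate}
\item[(i)] a closed two-step nilmanifold with a left-invariant
symplectic form, and
\item[(ii)] a complex projective manifold with a K\"ahler form,
\end{enumerate}
whose symplectic class is integral and whose Hofer--Zehnder capacity
is infinite.
\end{Theorem}

\begin{Remark}
The proof needs the monodromy $\psi$ to have infinite order, and it
does not decide whether the standard torus $\T^{2n}$ has finite
capacity. Note also that our Hamiltonians are only shown to have no
\emph{fast} periodic orbits. In contrast with Example
\ref{ex:Zehnder}, they do not provide a counterexample to almost
existence.
\end{Remark}

\section{A complex with valves}
\label{sec:valves}
Set $[m]=\{1,\ldots,m\}$. A \emph{signed index} is a pair $s=(i,\pm)$
with $i\in[m]$, and $-s$ is the same index with the opposite sign. A
\emph{pattern} $\sigma$ is a non-empty set of signed indices containing
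no pair $s,-s$. Its \emph{support} is the set of underlying indices.
For sets $A_s$ labeled by signed indices we write
$A_\sigma=\bigcup_{s\in\sigma}A_s$.

Let $R=\Z[z,z^{-1}]$. For subspaces of a space with fundamental group
$\Z$, homology with coefficients in $R$ means the homology of their
preimages in the universal covering.

\begin{Proposition}
\label{prop:P}
There exist a finite, connected, three-dimensional simplicial complex
$P$ with $\pi_1(P)\cong\Z$, subcomplexes $A_s$, and finite sets
$Q_s\subset A_s$ such that
\begin{enumerate}
\item[(P1)] no point lies in $A_{(i,+)}\cup A_{(i,-)}$ for four
different values of $i$;
\item[(P2)] every point of $Q_s$ is interior to a three-simplex and
lies in no $A_{s'}$ with $s'\neq s$;
\item[(P3)] for every pattern $\sigma$, the complex $A_\sigma$ is
connected, $\pi_1(A_\sigma)\to\pi_1(P)$ is an isomorphism, and
$$
H_*(P\ssminus Q_{-\sigma},\,A_\sigma;R)=0 .
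$$
\end{enumerate}
\end{Proposition}

The pair in (P3) will behave as the mapping torus of a map that
vanishes on relative homology. This map has to depend on $\sigma$
although $P$ does not, and the dependence is supplied by small
subcomplexes which we call valves. Mapping tori are used in a similar
way by Mather, \cite{Ma}, and realizing a product by a chain of
auxiliary cells is a form of Higman's linearization, \cite{Hi}.

\begin{proof}
\emph{The base.} Let $B$ be the barycentric subdivision of the
two-skeleton of the simplex with vertex set $[m]$, and let $B_i$ be
the closed star of the vertex $i$. Every point of $B$ lies in at most
three stars. Every triangle $\tau$ of $B$ is contained in exactly one
of them, which we denote by $B_{i(\tau)}$.

For a non-empty set $S\subset[m]$, the union
$B_S=\bigcup_{i\in S}B_i$ deformation retracts onto the two-skeleton
of the face spanned by $S$. Thus $B$ and $B_S$ are connected and
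simply connected. It follows that $H_*(B,B_S)$ is concentrated in
degree two and that the natural map
$$
\pi_S\colon H_2(B)\to H_2(B,B_S)
$$
is onto. The group $H_2(B,B_S)$ is the kernel of the boundary map on
$C_2(B,B_S)$, and hence a free direct summand. Therefore we can choose
a homomorphism $M_S\colon C_2(B,B_S)\to H_2(B)$ with
\begin{equation}
\label{eq:M}
\pi_S M_S=1\quad\text{on } H_2(B,B_S).
\end{equation}
Set $M_\emptyset=0$. For a fixed triangle $\tau$, the cycle $M_S\tau$
is a function of $S\subset[m]\ssminus\{i(\tau)\}$. By M\"obius
inversion, there are cycles $\lambda_{\tau,T}\in H_2(B)$, labeled by
the sets $T\subset[m]$ containing $i(\tau)$, such that
\begin{equation}
\label{eq:Mobius}
M_S\tau=\sum_{T:\ T\cap S=\emptyset}\lambda_{\tau,T}
\quad\text{whenever } i(\tau)\notin S .
\end{equation}

\emph{The two-skeleton.} Give $S^1$ one vertex and one edge. The cells
of $S^1\times B$ are then the cells $c$ of $B$ and their products
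$\hat c$ with the edge. In the universal covering,
$$
\p\hat c=(z-1)c-\widehat{\p c}.
$$
A \emph{valve of index $j$} is a triple $\nu=(\tau,T,j)$, where $T$
contains both $i(\tau)$ and $j$. For each $(\tau,T)$, order the valves
$(\tau,T,j)$ linearly so that the one with $j=i(\tau)$ comes first.

Take the two-skeleton of $S^1\times B$. For every valve $\nu$ of index
$j$, wedge on three two-spheres $\beta_\nu$, $\beta_\nu^+$ and
$\beta_\nu^-$ at the vertex $j$ of $B$. Call the result $P^{(2)}$; its
fundamental group is $\Z$. The union of $B$ and all the spheres is
simply connected, and we fix one lift of it to the universal covering.
Define the \emph{output} $o_\nu$ of a valve $\nu=(\tau,T,j)$ to be
$\beta_{\nu'}$ if $\nu'$ is the next valve, and $\lambda_{\tau,T}$ if
$\nu$ is the last one.

\emph{The three-cells.} We attach cells $D_\nu^+$, $D_\nu^-$ and
$\gamma_\nu$ for every valve, and a cell $e_\tau$ for every triangle,
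with boundaries
\begin{align}
\p D_\nu^\pm&=\beta_\nu-\beta_\nu^\pm,\label{eq:D}\\
\p\gamma_\nu&=\beta_\nu^++\beta_\nu^--\beta_\nu-o_\nu,\label{eq:gamma}\\
\p e_\tau&=(z-1)\tau-\widehat{\p\tau}
+\sum_{T\ni i(\tau)}\beta_{(\tau,T,i(\tau))}.\label{eq:e}
\end{align}
The right hand sides are cycles in the universal covering of
$P^{(2)}$, so attaching maps exist by the Hurewicz theorem. We choose
them with restricted images. The cell $D_\nu^\pm$ is attached within
$\beta_\nu\vee\beta_\nu^\pm$. Let $P_j^{(2)}$ be the union of the
two-skeleton of $S^1\times B_j$ and the spheres $\beta_\nu$ of index
$j$. Its preimage in the universal covering is simply connected, so
$e_\tau$ can be attached within $P^{(2)}_{i(\tau)}$. Denote the
resulting complex by $P$ and set
$$
A_{(j,\pm)}=P_j^{(2)}\ \cup\bigcup_{i(\tau)=j}e_\tau\ \cup
\bigcup_{\nu\text{ of index }j}\big(\beta_\nu^\pm\cup D_\nu^\pm\big).
$$

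To make $P$ simplicial, triangulate $P^{(2)}$, take the attaching maps
simplicial, and realize each three-cell as the simplicial mapping
cylinder of its attaching map with a cone over the free end. Let
$Q_{(j,\pm)}$ contain one point for each valve $\nu$ of index $j$,
chosen inside a three-simplex of the cone in $D_\nu^\pm$. Up to
homotopy, deleting this point deletes the cell $D_\nu^\pm$.

\emph{Verification.} Properties (P1) and (P2) hold by construction.
Fix a pattern $\sigma$ with support $S$. As a cell complex, $A_\sigma$
has for its two-skeleton that of $S^1\times B_S$ with some spheres
wedged on. This gives the first two assertions of (P3).

The homology in (P3) is computed by the complex $C$ freely generated
over $R$ by the cells that are not in $A_\sigma$ and have not been
deleted. A valve $\nu$ of index $j$ contributes to $C$ in one of two
ways.
\begin{itemize}
\item If $j\notin S$, all six cells of the valve are present. The
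relations \eqref{eq:D} and \eqref{eq:gamma} are equivalent, by a
unimodular change, to
$\beta_\nu=\beta_\nu^+=\beta_\nu^-=o_\nu$.
\item If $(j,\pm)\in\sigma$, then $\beta_\nu$, $\beta_\nu^\pm$ and
$D_\nu^\pm$ lie in $A_\sigma$, and $D_\nu^\mp$ is deleted. Only
$\gamma_\nu$ and $\beta_\nu^\mp$ remain, with
$\p\gamma_\nu=\beta_\nu^\mp-o_\nu$, while $\beta_\nu=0$ in $C$.
\end{itemize}
So the matrix of $\p$ from the three-cells of the valves to their
spheres is block triangular with unimodular diagonal blocks. These
three-cells and their boundaries therefore span an acyclic subcomplex
$C'$, and $C/C'$ is free on the remaining cells. In $C/C'$, the first
sphere $\beta_{(\tau,T,i(\tau))}$ of a chain of valves equals
$\pi_S\lambda_{\tau,T}$ if $T\cap S=\emptyset$, and equals zero
otherwise. By \eqref{eq:Mobius} and \eqref{eq:e}, in $C/C'$ we have
$$
\p e_\tau=z\tau-(\tau-\pi_SM_S\tau)-\widehat{\p\tau}
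\quad\text{for } i(\tau)\notin S.
$$
Thus $C/C'$ is the mapping cone of $z-g$ on $C_*(B,B_S)\otimes R$,
where the chain map $g$ equals $1-\pi_SM_S$ in degree two and the
identity in lower degrees. The homology of $(B,B_S)$ lies in degree
two, where $g$ vanishes on it by \eqref{eq:M}. Hence $z-g$ acts on
homology as the unit $z$, and $C$ is acyclic.
\end{proof}

\section{Plateaus}
\label{sec:plateaus}

\subsection{Neighborhoods}
For a compact convex set $C\subset\R^7$, let $d_C$ be the distance to
$C$. This function is convex and is $C^1$ outside $C$, and $d_C^2$ is
$C^1$ everywhere.

\begin{Lemma}
\label{lemma:regular}
Let $\CC$ be a finite family of compact convex sets, and let
$d=\min_{C\in\CC}d_C$. If $d(x)>0$ is small enough, there is a vector
at $x$ on which the differentials of all $d_C$ with $d_C(x)=d(x)$ are
negative.
\end{Lemma}

\begin{proof}
Let $\CC'=\{C\in\CC\mid d_C(x)=d(x)\}$. If no such vector exists, zero
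is a convex combination of the gradients of $d_C$, $C\in\CC'$. Then
$x$ minimizes the convex function $\max_{C\in\CC'}d_C$. Hence $d(x)$
is one of finitely many numbers, one for each subfamily of $\CC$.
\end{proof}

A partition of unity turns these vectors into a smooth vector field
along which $d$ strictly decreases. For small $\eps$, its flow
identifies $\{0<d\leq\eps\}$ with $\{d=\eps\}\times(0,\eps]$. In our
applications $\{d=0\}$ is semialgebraic, and hence a neighborhood
deformation retract. It follows that the inclusions
\begin{equation}
\label{eq:incl}
\{d=0\}\hookrightarrow\{d\leq\eps\}
\quad\text{and}\quad
\{d=\eps\}\hookrightarrow\{0<d\leq\eps\}
\end{equation}
are homotopy equivalences. By mollifying $d$, we can also slide the
level $\{d=\eps\}$ slightly along the flow lines, to either side, so
that it becomes a smooth hypersurface transverse to them. It can be
kept fixed on any compact part where it is already smooth. We call
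this \emph{rounding}.

Embed $P$ simplicially in $\R^7$, by general position. Let $X$ be a
small rounded neighborhood of $P$, of radius $r_0$. Then $X$ is a
compact smooth manifold with boundary, and the inclusions
$P\hookrightarrow X$ and $\p X\hookrightarrow X\ssminus P$ are homotopy
equivalences. Write $X=\{b\geq 0\}$, where $b$ is smooth and has
$\p X$ as its regular zero level.

Near each marked point $q\in\bigcup_s Q_s$ choose orthogonal
coordinates $(x',x'')\in\R^3\times\R^4$, centered at $q$, in which
$P=\{x''=0\}$. We may assume that $X=\{|x''|\leq r_0\}$ in the region
$\{|x'|,|x''|\leq 2r_0\}$ and that these regions are disjoint. The
disk
$$
E_q=\{x'=0,\ |x''|\leq r_0\}
$$
is transverse to $P$ and meets it only at $q$. For a signed index $s$,
define two finite families of compact convex sets:
$$
\CA_s=\{\text{simplices of }A_s\}\cup\{E_q\mid q\in Q_s\},
\qquad
\CE_s=\{E_q\mid q\in Q_{-s}\}.
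$$

Fix $\eps<r_0$ so small that the following conditions hold.
\begin{enumerate}
\item[(N1)] Lemma \ref{lemma:regular} applies to every family
$\CA_\sigma$ in the range $0<d\leq 2\eps$.
\item[(N2)] The closed $\eps$-neighborhood of $P$ lies in the interior
of $X$.
\item[(N3)] If the closed $2\eps$-neighborhoods of some simplices of
$P$ and some disks $E_q$ have a common point, then so do these
simplices and disks.
\end{enumerate}
Set $f_C=\eps^2-d_C^2$.

\subsection{Flows across plateaus}
The \emph{plateau} of a pattern $\sigma$ is the compact set
$$
Z_\sigma=\{x\in X\mid f_C(x)\leq 0\text{ for all }
C\in\CA_\sigma\cup\CE_\sigma\}.
$$

\begin{Proposition}
\label{prop:flow}
For every pattern $\sigma$ there exist a smooth vector field
$\zeta_\sigma$ and a smooth function $G_\sigma$ on $\R^7$ such that,
at the points of $Z_\sigma$,
\begin{enumerate}
\item[(F1)] $df_C(\zeta_\sigma)>0$ whenever $C\in\CA_\sigma$ and
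$f_C=0$;
\item[(F2)] $df_C(\zeta_\sigma)<0$ whenever $C\in\CE_\sigma$ and
$f_C=0$;
\item[(F3)] $db(\zeta_\sigma)>0$ whenever $b=0$;
\item[(F4)] $dG_\sigma(\zeta_\sigma)>0$.
\end{enumerate}
\end{Proposition}

We use the $s$-cobordism theorem in the following form; see
\cite{Ke,Mi}. Let $Y$ be a compact connected smooth cobordism of
dimension at least six between manifolds with boundary, with a product
structure given on its side. Assume that the inclusions of both ends
are homotopy equivalences and that $\pi_1(Y)\cong\Z$, so that the
Whitehead group vanishes, \cite{Hi}. Then the product structure
extends to $Y$.

\begin{proof}
Write $Z=Z_\sigma$. Let $A$ and $E$ be the unions of the families
$\CA_\sigma$ and $\CE_\sigma$, and let $N$ and $N'$ be their closed
$\eps$-neighborhoods in $X$. By (P2) and (N3), $N$ and $N'$ are
disjoint, and $N'$ is a disjoint union of tubes
$\{|x'|\leq\eps,\ |x''|\leq r_0\}$. Let $\p_+Z$ be the frontier of $N$
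in $X$, and let $\p_-Z$ be the closure of $\p Z\ssminus\p_+Z$.

\emph{The field near the boundary.} By (N2), a point of $\p X$ is
within distance $\eps$ of at most one member of
$\CA_\sigma\cup\CE_\sigma$, and that member is a disk. There the
functions involved are $|x'|$ and $|x''|$, whose differentials are
independent. Together with (N1), this shows that (F1)--(F3) can be
satisfied near each point of $\p Z$. These conditions are convex.
Hence they hold for a smooth vector field $\zeta_0$ defined near
$\p Z$, which enters $Z$ through $\p_-Z$ and exits through $\p_+Z$.

The field used to obtain \eqref{eq:incl} for $\CA_\sigma$ can be taken
tangent to $\p X$, since near $\p X$ we may take it radial in $x'$.
Therefore $A\hookrightarrow N$ and $\p_+Z\hookrightarrow N\ssminus A$
are homotopy equivalences. So is $A_\sigma\hookrightarrow A$.

\emph{Fundamental groups.} The sets $P$, $A$ and $E$ have codimension
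at least three in $X$, and their intersections with $\p X$ have
codimension at least three in $\p X$. Deleting them from a connected
open subset of $X$ leaves it connected and preserves its fundamental
group. Since $Z$ is a deformation retract of $X\ssminus(A\cup E)$, the
map $\pi_1(Z)\to\pi_1(X)$ is an isomorphism. The same is true for
$\p_+Z\simeq N\ssminus A$, by (P3), and for
$\p X\simeq X\ssminus P$.

Furthermore, $\p_-Z$ is obtained from $\p X$ by removing a copy of
$D^3\times S^3$ for each disk in $\CA_\sigma\cup\CE_\sigma$ and gluing
in $S^2\times D^4$ for each disk in $\CE_\sigma$. By van Kampen's
theorem, this does not change the fundamental group. Thus both
$\p_\pm Z$ are connected, and their inclusions into $Z$ induce
isomorphisms onto $\pi_1(Z)\cong\Z$.

\emph{Homology.} Each disk of $E$ meets $P$ transversely in a single
point of $Q_{-\sigma}$. By excision, the map
$$
H_*(P,P\ssminus Q_{-\sigma};R)\to H_*(X,X\ssminus E;R)
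$$
is an isomorphism. By the five lemma, so is the map induced by
$P\ssminus Q_{-\sigma}\hookrightarrow X\ssminus E$. Using excision
again and then (P3), we obtain
$$
H_*(Z,\p_+Z;R)\cong H_*(X\ssminus E,N;R)
\cong H_*(P\ssminus Q_{-\sigma},A_\sigma;R)=0.
$$
Poincar\'e duality gives $H_*(Z,\p_-Z;R)=0$. By Whitehead's theorem,
both inclusions $\p_\pm Z\hookrightarrow Z$ are homotopy equivalences.

\emph{The field on the plateau.} Round $\p_+Z$ and $\p_-Z$ by sliding
them into $Z$ along the flow lines of $\zeta_0$. Keep them fixed near
their intersection, where both are smooth and meet transversely. This
gives $Z'\subset Z$, homeomorphic to $Z$, with smooth faces $\p_\pm Z'$
transverse to $\zeta_0$. Near $\p_+Z'\cap\p_-Z'$, short flow lines of
$\zeta_0$ run from one face to the other. Cutting off a neighborhood
of this corner along such flow lines leaves a cobordism with a product
side, and the $s$-cobordism theorem applies. Hence $Z'$ carries a
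vector field $\zeta_1$, transverse to both faces, all of whose orbits
run from $\p_-Z'$ to $\p_+Z'$ in finite time.

Choose collars of the two faces in $Z'$ so thin that both $\zeta_0$
and $\zeta_1$ are positively transverse to their levels. Let
$\zeta_\sigma$ equal $\zeta_0$ near $\p Z'$ and on $Z\ssminus Z'$,
equal $\zeta_1$ on $Z'$ off the collars, and be a convex combination of
the two in between. Extend it to a compactly supported field on
$\R^7$. Then (F1)--(F3) hold. An orbit that meets one of the collars
or $Z\ssminus Z'$ leaves $Z$ in forward or backward time. Any other
orbit in $Z$ is an orbit of $\zeta_1$, and so reaches a collar. Thus
$Z$ contains no complete orbit, and by compactness every orbit leaves
$Z$ in forward time.

Finally, for $x\in Z$ take a flow box around an orbit segment that
passes through $x$ and ends outside $Z$. It supports a smooth function
whose derivative along $\zeta_\sigma$ is positive at $x$ and is
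negative only outside $Z$. A finite sum of such functions satisfies
(F4).
\end{proof}

\section{Admissible Hamiltonians near thin sets}
\label{sec:Ham}

\subsection{Moving boxes}
By compactness, the inequalities of Proposition \ref{prop:flow}
persist near the plateaus. We can therefore fix a positive number
$\eta<\min\{1,\eps^2,\max b\}$ with the following property for every
pattern $\sigma$. If $x\in X$ and $f_C(x)\leq 2\eta$ for all
$C\in\CA_\sigma\cup\CE_\sigma$, then at $x$
\begin{equation}
\label{eq:near}
\begin{aligned}
df_C(\zeta_\sigma)&>0 &&\text{if } C\in\CA_\sigma\text{ and }
f_C\geq-\eta,\\
df_C(\zeta_\sigma)&<0 &&\text{if } C\in\CE_\sigma\text{ and }
f_C\geq-\eta,\\
db(\zeta_\sigma)&>0 &&\text{if } b\leq\eta,\\
dG_\sigma(\zeta_\sigma)&>0.
\end{aligned}
\end{equation}

Choose smooth functions $\kappa$, $\rho$ and $f_0$ as follows.
\begin{itemize}
\item $\kappa=0$ on $(-\infty,0]$, $\kappa'\geq 0$ everywhere, and
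$\kappa'=1$ on $[\eta,\infty)$.
\item $\rho=0$ on $(-\infty,0]$, $\rho'>0$ on $(0,\infty)$, and
$\rho(1)=2$.
\item $f_0$ is a non-decreasing function of $b$, equal to $-1$ where
$b\leq 0$ and to $1$ where $b\geq\eta$.
\end{itemize}
For a signed index $s$, set
\begin{equation}
\label{eq:xi}
\xi_s(x,t)=\sum_{C\in\CA_s}\kappa\big(f_C(x)+t\big)
-\sum_{C\in\CE_s}\kappa\big(f_C(x)-t\big).
\end{equation}
The box over $x$ at time $t$ is
$\prod_i[-\xi_{(i,-)},\,\xi_{(i,+)}]$. Note that $\p_t\xi_s$ is the
sum of the values of $\kappa'$ over all terms in \eqref{eq:xi}, and in
particular is non-negative. Since $\CE_s\subset\CA_{-s}$, we also have
\begin{equation}
\label{eq:nonempty}
\xi_s+\xi_{-s}\geq 0\quad\text{for } t\geq 0.
\end{equation}
For $t\in[0,\eta]$, the term of $C$ vanishes unless $d_C(x)<2\eps$.
Thus (P1), (P2) and (N3) give
\begin{equation}
\label{eq:sparse}
\xi_{(i,+)}(x,t)=\xi_{(i,-)}(x,t)=0
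\quad\text{for all but at most three indices } i .
\end{equation}

All choices so far are now fixed. Let $\delta\in(0,1)$ be arbitrary.
For $s=(i,\pm)$ write $y_s=\pm y_i$, and set
$$
F(x,y,t)=\sum_s\rho\left(\frac{y_s-\xi_s(x,t)}{\delta}\right)-t-f_0(x).
$$
This is a $C^1$-function with $\p_tF\leq-1$. Hence the equation $F=0$
defines a $C^1$-function $t=H(x,y)$ on $\R^n$.

\begin{Lemma}
\label{lemma:H}
There are constants $L_0$ and $\Lambda_0$, independent of $\delta$,
such that the following holds.
\begin{enumerate}
\item[(i)] The set $\{H<0\}$ is non-empty, and $\{H\leq\eta\}$ lies
within $\ell^\infty$-distance $\delta$ of $K_{L_0}$.
\item[(ii)] On the compact set $\Sigma=\{0\leq H\leq\eta\}$ we have
$|\nabla_xH|\leq\Lambda_0$.
\item[(iii)] Assume that at a point of $\Sigma$ the vector
$\nabla_yH$ is non-zero and that each of its non-zero coordinates has
absolute value at least one. Let $\sigma$ be the pattern of the signs
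of these coordinates. Then, at this point,
$$
d_xH(\zeta_\sigma)\leq 0\quad\text{and}\quad
dG_\sigma(\zeta_\sigma)>0 .
$$
\end{enumerate}
\end{Lemma}

\begin{proof}
Pick $x$ with $f_0(x)=1$. By \eqref{eq:nonempty}, the box over $x$ at
time zero contains a point $y$. Then $F(x,y,0)=-1$, and so
$H(x,y)<0$. Next, $H(x,y)\leq\eta$ means that $F(x,y,\eta)\leq 0$.
This forces $f_0(x)\geq-\eta$, so that $x\in X$. It also forces every
$\rho$-term to be at most $2$, so that
$y_s\leq\xi_s(x,\eta)+\delta$ for all $s$. Now (i) follows from
\eqref{eq:sparse}.

Consider a point of $\Sigma$. With $t=H(x,y)$, set
$$
c_s=\frac1\delta\,\rho'\left(\frac{y_s-\xi_s}{\delta}\right)\geq 0
\quad\text{and}\quad
\Delta=1+\sum_s c_s\,\p_t\xi_s .
$$
Implicit differentiation gives
\begin{equation}
\label{eq:grad}
\p_{y_i}H=\frac{c_{(i,+)}-c_{(i,-)}}{\Delta},
\qquad
d_xH=-\frac1\Delta\Big(df_0+\sum_s c_s\,d_x\xi_s\Big).
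\end{equation}
By \eqref{eq:xi}, the second formula expresses $-d_xH$ as a convex
combination of $df_0$ and the covectors $\pm df_C$. These are bounded
on $X$ and do not depend on $\delta$, which proves (ii).

To prove (iii), observe that $c_s>0$ exactly when $y_s>\xi_s$. By
\eqref{eq:nonempty}, $c_s$ and $c_{-s}$ cannot both be positive. Hence
$\sigma=\{s\mid c_s>0\}$. For $s\in\sigma$, the hypothesis reads
$$
c_s\geq\Delta\geq 1+c_s\,\p_t\xi_s ,
$$
and therefore $\p_t\xi_s<1$. So $\kappa'<1$ in every term of $\xi_s$,
and $f_C(x)<2\eta$ for all $C\in\CA_\sigma\cup\CE_\sigma$. Thus
\eqref{eq:near} holds at $x$, and in particular
$dG_\sigma(\zeta_\sigma)>0$.

A term of $\xi_s$ with $\kappa'>0$ has $f_C>-\eta$, and $df_0\neq 0$
only where $b<\eta$. By \eqref{eq:near}, we have
$df_0(\zeta_\sigma)\geq 0$ and $d_x\xi_s(\zeta_\sigma)\geq 0$ for all
$s\in\sigma$. The inequality $d_xH(\zeta_\sigma)\leq 0$ now follows
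from \eqref{eq:grad}.
\end{proof}

\subsection{Removing the fast orbits}

\begin{proof}[Proof of Theorem \ref{thm:thin}]
Let $\CR_0$ be the union of those rays in \eqref{eq:rays} that lie in
$\{0\}\times\R^m$. For a primitive vector $v\in\Z^m$, let $\sigma(v)$
be its pattern of signs, and set
$$
\Sigma_v=\{p\in\Sigma\mid\nabla H(p)\in[1,\infty)\cdot(0,v)\}.
$$
These sets are compact and disjoint. Only finitely many of them are
non-empty, because $\nabla H$ is bounded on $\Sigma$. Choose
neighborhoods $O_v\subset\R^n$ of the non-empty ones, with disjoint
compact closures, such that $\nabla H(\bar O_v)$ meets no ray of
$\CR_0$ other than that of $v$. Let $\Theta$ be a smooth, compactly
supported function equal to $G_{\sigma(v)}(x)$ on $O_v$, and set
$H_1=H-\mu\Theta$.

We claim that, for small $\mu>0$,
\begin{equation}
\label{eq:avoid}
\nabla H_1(p)\notin\CR_0\quad\text{for all } p\in\Sigma.
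\end{equation}
On the compact set $\Sigma\ssminus\bigcup O_v$, the gradient of $H$
stays at a positive distance from $\CR_0$, so the claim holds there.
At a point $p\in\Sigma\cap O_v$, it can fail for small $\mu$ only if
$\nabla H_1(p)\in[1,\infty)\cdot(0,v)$. Since $\Theta$ is independent
of $y$ on $O_v$, we then have
$\nabla_yH(p)=\nabla_yH_1(p)\in[1,\infty)\cdot v$. Lemma
\ref{lemma:H}(iii) applies with $\sigma=\sigma(v)$ and yields
$$
d_xH_1(\zeta_\sigma)=d_xH(\zeta_\sigma)-\mu\,dG_\sigma(\zeta_\sigma)<0.
$$
This contradicts $\nabla_xH_1(p)=0$ and proves \eqref{eq:avoid}.

Condition \eqref{eq:avoid} is $C^1$-open. Taking $\mu$ small and
approximating $H_1$, we obtain a smooth function $H_2$ such that
$|H_2-H|<\eta/4$ on $\R^n$, while on $\Sigma$
$$
\nabla H_2\notin\CR_0\quad\text{and}\quad
|\nabla_xH_2|<\Lambda:=\Lambda_0+1.
$$
Let $\chi$ be a smooth function, equal to $\eta/4$ on
$(-\infty,\eta/4]$ and to zero on $[3\eta/4,\infty)$, with
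$-1\leq\chi'\leq 0$. Set
$$
H_3(x,y)=\chi\big(H_2(x/\Lambda,\,y)\big).
$$
Where $\chi'\neq 0$, the point $(x/\Lambda,y)$ lies in $\Sigma$, and
hence $|\nabla_xH_3|<1$. Thus $\nabla H_3\in\CR$ would force
$\nabla_xH_3=0$. As $\CR_0$ is invariant under multiplication by
numbers of absolute value at least one, we would then have
$\nabla H_2\in\CR_0$ at a point of $\Sigma$, which is impossible.

By Lemma \ref{lemma:H}(i), $H_3$ is therefore admissible, with maximum
$\eta/4$, and its support lies within distance $\Lambda\delta$ of
$K_{\Lambda L_0}$. Put $c=4a/\eta$ and $L=c\Lambda L_0$. The function
$cH_3(p/c)$ has the same set of gradients as $H_3$, has maximum $a$,
and is supported within distance $c\Lambda\delta$ of $K_L$. Since $L$
does not depend on $\delta$, and $\delta$ is arbitrary, the theorem
follows.
\end{proof}

\section{Closed manifolds}
\label{sec:closed}
The embedding below has two steps. First we wrap a large domain around
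the fibers of $\R^2\times\T^{40}$ by a linear shear. This is a variant
of an embedding due to Polterovich, described in \cite{Gu}. We then
use the monodromy to keep the sheets of the mapping torus apart, which
is possible because $K_L$ is thin.

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Fix $a>0$, and let $L$ be given by Theorem \ref{thm:thin} with $m=14$.
Let $y_0=(0,y_0'')\in\R^{14}$, where all seven coordinates of $y_0''$
equal $\sqrt 2$, and set
$$
Y=y_0+\big(\Pi\cap[-L,L]^{14}\big).
$$
Using polar coordinates, embed $(-L-1,L+1)^7\times\T^7$ symplectically
into a bounded open set $D\times D'\subset\R^2\times\R^{12}$. By
Theorem \ref{thm:thin} and a translation in $y$,
\begin{equation}
\label{eq:domain}
\chz(D\times D'\times U\times\T^{14})\geq a
\end{equation}
for every neighborhood $U$ of $Y$. It suffices to embed this product
into $W_{k,r}$ for one such $U$. Fix a bounded neighborhood $U_0$ of
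$Y$.

\emph{Wrapping around the fibers.} Let
$V=\R^{12}\times\R^{14}\times\T^{14}$, with points $u=(w,y,\theta)$.
Pick a linear function $\ell(w,y)$ that is injective on $\Z^{26}$. Its
Hamiltonian flow $\varphi^t_\ell$ on $V$, defined by
$i_{X_\ell}\omega_0=-d\ell$, consists of translations and preserves
$y$. The map
$$
\Psi(t,h,u)=\big(t,\ h-\ell(u),\ \varphi_\ell^t(u)\big)
$$
is a symplectomorphism of $\R^2\times V$.

Only finitely many non-zero vectors $\lambda\in\Z^{26}$ are
differences of points of $D'\times U_0$. After a linear
area-preserving change of $D$, we may assume that the variation of $h$
on $D$ is smaller than $|\ell(\lambda)|$ for each of them. Suppose that
two points of $\Omega=D\times D'\times U_0\times\T^{14}$ have the same
image under $\Psi$ modulo $\Z^{26}$. Then their $t$-coordinates agree,
their $(w,y)$-coordinates differ by some $\lambda\in\Z^{26}$, and their
$h$-coordinates differ by $\ell(\lambda)$. Hence $\lambda=0$, and the
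points coincide.

Thus $\Psi$ embeds $\Omega$ as a bounded subset of
$\R^2\times\T^{40}$. Composing with one more linear area-preserving
map of $\R^2$, we obtain, for some $J>0$, a symplectic embedding
\begin{equation}
\label{eq:embedding}
\Omega\hookrightarrow(-J,J)\times(-r,r)\times\T^{40}
\end{equation}
that preserves $y$ modulo $\Z^{14}$.

\emph{Separating the sheets.} The map $\psi$ acts on the $y$-torus by
$g(y',y'')=(y'+y'',y'')$. Let $\bar Y$ be the image of $Y$ in this
torus. We claim that
\begin{equation}
\label{eq:disjoint}
g^j(\bar Y)\cap\bar Y=\emptyset\quad\text{for all } j\neq 0.
\end{equation}
Otherwise $g^j(y_0+\alpha)\equiv y_0+\beta$ for some
$\alpha,\beta\in\Pi$. Comparing the first seven coordinates, we get
$$
jy_0''\equiv\beta'-\alpha'-j\alpha''\pmod{\Z^7}.
$$
Together, $\alpha$ and $\beta$ have at most six non-zero coordinates,
so some coordinate of the right hand side vanishes. Then
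$j\sqrt2\in\Z$, which is absurd.

Since $\bar Y$ is compact, \eqref{eq:disjoint} continues to hold for
$0<|j|\leq 2J|k|$ when $Y$ is replaced by a small neighborhood
$U\subset U_0$. Restricted to $D\times D'\times U\times\T^{14}$, the
embedding \eqref{eq:embedding} then stays injective after projection
to $W_{k,r}$. By \eqref{eq:domain}, $\chz(W_{k,r})\geq a$, and $a$ is
arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Taking products with elliptic curves, we reduce the theorem to the
case $2n=42$. It is enough to produce rational examples, since the
form can then be rescaled.

Both examples are flat $\T^{40}$-bundles $\pi\colon W\to C$ over a
closed surface, with monodromy in $\mathrm{Sp}(40,\Z)$. On such a
bundle $\omega_0$ defines a closed two-form. We use the symplectic form
$$
\omega=\omega_0+\pi^*\omega_C,
$$
where $\omega_C$ is an area form of total area one. Its class is
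rational. Indeed, fiberwise multiplication by two acts by $2^q$ on the
$q$-th row of the Leray spectral sequence. Hence its eigenspace in
$H^2(W;\R)$ with eigenvalue four is defined over $\Q$ and restricts
injectively to a fiber. The class $[\omega_0]$ lies in this eigenspace
and is integral on the fiber.

If a simple closed curve in $C$ has monodromy $\psi^k$, then the part
of $W$ over a thin annulus around this curve is symplectomorphic to
$W_{\pm k,r}$ for some $r>0$. In that case $\chz(W)=\infty$ by Theorem
\ref{thm:torus}.

For (i), take $C=\T^2$ with monodromies $\psi$ and the identity. Since
$(\psi-1)^2=0$, the total space is a two-step nilmanifold, and $\omega$
is left-invariant for a constant form $\omega_C$.

For (ii), let $\mathcal M$ be the moduli space of principally polarized
abelian varieties of dimension twenty with level-three structure. This
is a smooth quasi-projective variety. Its fundamental group is the
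principal congruence subgroup $\Gamma(3)\subset\mathrm{Sp}(40,\Z)$,
which contains $\psi^3$. The boundary of $\mathcal M$ in the Satake
compactification has codimension twenty. Hence a generic
one-dimensional linear section is a smooth projective curve
$C_0\subset\mathcal M$. By the Lefschetz theorem for quasi-projective
varieties, \cite[Part II]{GM}, the map $\pi_1(C_0)\to\Gamma(3)$ is
onto. Choose a loop in $C_0$ with monodromy $\psi^3$. By Scott's
theorem, \cite{Sc}, there is a finite unramified covering $C\to C_0$ in
which this loop lifts to a loop freely homotopic to a simple closed
curve.

Let $W\to C$ be the pull-back of the universal abelian variety. It is a
projective manifold of complex dimension $21$ and a flat torus bundle
as above. Up to a positive factor, $\omega_0$ is the Betti form, which
is a semi-positive $(1,1)$-form and is positive on the fibers; see
\cite{Mo} and \cite[Section 2]{DGH}. Therefore $\omega$ is a K\"ahler
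form, and the proof is complete.
\end{proof}

\end{document}
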